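# Moving contact lines at arbitrary contact angle: well-posedness and stability for two-phase Navier–Stokes and Navier–Stokes/Mullins–Sekerka flow in three dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Two immiscible viscous fluids with surface tension fill a smooth bounded container in $\mathbb R^3$. They obey the Navier slip condition, and their interface meets the wall at a prescribed angle along a moving contact line. Existence and uniqueness for this problem were known only for a right angle. We prove local well-posedness for every angle in $(0,\pi)$, all densities and viscosities, and smooth initial data of any size, with or without Mullins–Sekerka diffusion. Near stable capillary surfaces we prove global existence and exponential convergence. The proof requires no knowledge of the singular exponents at the contact line.

## 1. Introduction

### 1.1. The problem

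Let $\Omega\subset\mathbb R^3$ be a bounded smooth domain with outer normal $n$. An interface $\Gamma(t)$ with $\partial\Gamma(t)\subset\partial\Omega$ separates two fluids $\Omega^\pm(t)$. Let $\nu$ be its normal pointing into $\Omega^+(t)$, $H=\operatorname{div}_\Gamma\nu$ its mean curvature, and $V_\Gamma$ its normal velocity. Write $[f]=f^+-f^-$.

The density $\rho>0$, viscosity $\mu>0$ and wall friction $\beta\ge0$ are constant in each phase. Fix a surface tension $\sigma>0$, an angle $\alpha\in(0,\pi)$, a mobility $m\ge0$, and a potential $\Psi\in C^\infty(\overline\Omega)$, such as gravity. With the stress $\mathsf T=2\mu Du-\pi I$, where $Du$ is the symmetric gradient, the system is

$$
\begin{aligned}
&\rho\,\partial_tu+((\rho u+J)\cdot\nabla)u-\operatorname{div}\mathsf T=-\rho\nabla\Psi,\quad \operatorname{div}u=0&&\text{in }\Omega\setminus\Gamma,\\
&[u]=0,\quad[\mathsf T]\nu=\sigma H\nu,\quad V_\Gamma=u\cdot\nu+m[\partial_\nu\eta]&&\text{on }\Gamma,\\
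&u\cdot n=0,\quad(\mathsf Tn+\beta u)_{\tan}=0&&\text{on }\partial\Omega,\\
&\nu\cdot n=-\cos\alpha&&\text{on }\partial\Gamma .
\end{aligned}\tag{1.1}
$$

Here $J=m[\rho]\nabla\eta$, and the chemical potential $\eta\in H^1(\Omega)$ solves

$$\Delta\eta=0\text{ in }\Omega\setminus\Gamma,\qquad\partial_n\eta=0\text{ on }\partial\Omega,\qquad\eta=K:=\sigma H-[\rho]\Psi\text{ on }\Gamma.\tag{1.2}$$

For $m=0$, $\eta$ drops out and (1.1) is the classical moving contact line problem. For $m>0$ it is the Navier–Stokes/Mullins–Sekerka model of Abels, Garcke and Grün [1]. With $E(\Gamma)=\sigma|\Gamma|-\sigma\cos\alpha\,|\partial\Omega^-\cap\partial\Omega|+\int_\Omega\rho\Psi$, the energy law is

$$\frac d{dt}\Big(\int_\Omega\frac\rho2|u|^2+E(\Gamma)\Big)=-\int_\Omega\big(2\mu|Du|^2+m|\nabla\eta|^2\big)-\int_{\partial\Omega}\beta|u|^2.\tag{1.3}$$

### 1.2. Previous results

Without boundary contact the problem is well understood; see [18] for $m=0$ and [4] for $m>0$. With boundary contact, the best results known to me are the following.

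* **Two fluids, right angle.** Wilke [22] ($m=0$) and Rauchecker and Wilke [19] ($m>0$) prove well-posedness and study stability near a flat interface in a cylinder. Abels, Rauchecker and Wilke [3] treat the pure Mullins–Sekerka flow. This theory rests on reflection across the wall, which requires $\alpha=\pi/2$.
* **Weak solutions, other angles.** For $m>0$, Abels and Poiatti [2] construct global varifold solutions, building on Hensel and Stinson [14]. They do not prove uniqueness.
* **One fluid, near equilibrium.** In two dimensions, with a dynamic contact law that adds dissipation at the contact points, stability and well-posedness are due to Guo and Tice [11], Guo, Tice, Wu, Yang and Zheng [12], and Yang [23]. A recent preprint of Guo, Tice and Yang [13] addresses the asymptotic stability of liquid–vapour capillary surfaces in three dimensions.
* **One fluid, prescribed angle.** Gnann, Knüpfer, Lam, Masmoudi and Sauer [9] prove local well-posedness for two-dimensional Stokes flow in a wedge. They assume a sufficiently small angle and small data satisfying two compatibility conditions. They also describe the singularity at the contact point.

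To my knowledge, Theorem 1 below is the first existence and uniqueness theorem for (1.1) with $\alpha\ne\pi/2$, both for $m=0$ and for $m>0$. It needs no small angle, no contact line dissipation, and no closeness to an equilibrium.

### 1.3. Setting and results

Let $\Sigma\subset\overline\Omega$ be a smooth compact embedded surface with $\partial\Sigma=\Sigma\cap\partial\Omega$. Assume that it separates $\Omega$ into open sets $\Omega^\pm$ and meets $\partial\Omega$ at the angle $\alpha$.

Choose a smooth vector field tangent to $\partial\Omega$ with normal component $1$ on $\Sigma$. Its flow identifies a neighbourhood of $\Sigma$ with $\Sigma\times(-d,d)\ni(y,z)$. Reparametrise $z$ along each flow line so that $dx=dA(y)\,dz$. Put $e_z=\partial_z$, and write vector fields as $u=(u',u^z)$. On a graph $\Gamma_h=\{z=h(y)\}$,

$$V_\Gamma\,dA_\Gamma=h_t\,dA,\qquad u\cdot\nu\,dA_\Gamma=(u^z-u'\cdot\nabla h)\,dA.\tag{1.4}$$

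Lemma 2.4 gives a linear extension $\theta=\mathcal Eh$ supported in $|z|\le d/2$. Let $\Theta=\Theta_h:(y,z)\mapsto(y,z+\theta)$, extended by the identity.

For $s>0$, $H^{-s}$ always denotes the dual of the Sobolev space $H^s$. Fix a finite set $\mathcal Z$ generating the module of smooth vector fields on $\overline\Omega$ tangent to both $\partial\Omega$ and $\Sigma$. On $\Omega$, $\Sigma$, $\partial\Omega$ or $\partial\Sigma$, define the *conormal spaces*
$$H^s_*=\{f\in H^s:\ Zf\in H^s\text{ for all }Z\in\mathcal Z\}.$$
Let $k=1$ if $m=0$ and $k=3$ if $m>0$. For $0<\varepsilon\le1/8$ and $6/\varepsilon<p<\infty$, set

$$\ell=1+\tfrac k2+\varepsilon,\qquad q=\ell-\tfrac32,\qquad r=1+\tfrac\varepsilon2,$$
$$\mathbb U=L^p(\mathbb R;H^{1+\varepsilon}(\Omega))\cap H^{1/2,p}(\mathbb R;H^\varepsilon(\Omega)),\qquad
\mathbb H=L^p(\mathbb R;H^\ell(\Sigma))\cap H^{1,p}(\mathbb R;H^{\ell-k}(\Sigma)).$$

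Here $H^{\kappa,p}$ is the Bessel potential space. Replacing each $H^s$ by $H^s_*$ defines $\mathbb U_*$ and $\mathbb H_*$. We will see that $\mathbb U_*\subset C_b(\mathbb R;C(\overline\Omega))$ and $\mathbb H_*\subset C_b(\mathbb R;C^1(\Sigma))$.

Call $(u,h)$ *admissible* if $\Theta_h$ is a $C^1$ diffeomorphism of $\overline\Omega$, $u$ is divergence free and tangent to $\partial\Omega$, and $\Gamma_h$ meets $\partial\Omega$ at the angle $\alpha$ at every contact point.

**Definition.** A *solution* on $[0,T]$ is a pair $(u,h)$, admissible at each time, such that $(u\circ\Theta,h)$ is the restriction of an element of $\mathbb U_*\times\mathbb H_*$ and, with $\eta$ given by (1.2),

$$\iint \mathbf 1_{\Omega^-(t)}(\partial_t\zeta+u\cdot\nabla\zeta)-m\nabla\eta\cdot\nabla\zeta=0,\tag{1.5}$$
$$\iint-\rho u\cdot\partial_t\varphi-u\cdot((\rho u+J)\cdot\nabla)\varphi+2\mu Du:D\varphi+\int\!\!\int_{\partial\Omega}\beta u\cdot\varphi+\int\delta E[\varphi]\,dt=0.\tag{1.6}$$

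The test functions belong to $C_c^\infty((0,T)\times\overline\Omega)$, and $\varphi$ is divergence free and tangent to $\partial\Omega$. The first variation of $E$ is
$$\delta E[\varphi]=\sigma\int_\Gamma\operatorname{div}_\Gamma\varphi-\sigma\cos\alpha\int_{\partial\Omega^-\cap\partial\Omega}\operatorname{div}_{\partial\Omega}\varphi+\int_\Omega\rho\nabla\Psi\cdot\varphi .$$

**Theorem 1 (well-posedness).** *Let $\alpha\in(0,\pi)$, $m\ge0$ and $\Sigma$ be arbitrary. Let $\bar u\in C^\infty(\overline\Omega)$ be any divergence-free field tangent to $\partial\Omega$. There is $\varepsilon_0>0$ such that, for $0<\varepsilon\le\varepsilon_0$ and $6/\varepsilon<p<\infty$, there are $T,\delta>0$ with the following property. Every admissible $(u_0,h_0)$ with*
$$d_0:=\|u_0\circ\Theta_{h_0}-\bar u\|_{H^{1+\varepsilon}_*}+\|h_0\|_{H^\ell_*}<\delta$$
*is the initial value of a unique solution on $[0,T]$. The pair $(u\circ\Theta,h)$ depends Lipschitz continuously on its initial value. On $(0,T)$ it is smooth in time with values in $H^{1+\varepsilon}_*\times H^\ell_*$, and (1.3) holds.*

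Taking $(u_0,h_0)=(\bar u,0)$ covers all smooth initial states with the correct contact angle.

An *equilibrium* is an interface with contact angle $\alpha$ on which $K$ is constant. If $\Sigma$ is an equilibrium, let $Q$ be the second derivative of $h\mapsto E(\Gamma_h)$ at $0$. In our coordinates the volume constraint is exactly $\int_\Sigma h=0$.

**Theorem 2 (global existence and stability).** *Let $\beta^\pm>0$, and let $\Sigma$ be a connected equilibrium. Suppose that $Q\ge0$ on the mean-zero functions in $H^1(\Sigma)$, with null space $\mathcal K$. If $\mathcal K\neq\{0\}$, suppose also that there is a smooth family of smooth mean-zero functions $h_a=a+O(|a|^2)$, for small $a\in\mathcal K$, such that each $\Gamma_{h_a}$ is an equilibrium.*

*Take $\bar u=0$ and $\varepsilon,p$ as in Theorem 1. There are $\delta,c,C>0$ such that every admissible datum with $\int h_0=0$ and $d_0<\delta$ has a unique solution on $[0,\infty)$. For some $a\in\mathcal K$,*
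$$|a|+\sup_{t\ge0}e^{ct}\big(\|u(t)\|_{L^\infty}+\|h(t)-h_a\|_{C^1}\big)\le Cd_0 .$$

If $\mathcal K=\{0\}$, the limit is $\Sigma$. Nontrivial $\mathcal K$ allows for symmetries, such as translations of a drop on a flat part of the wall. Dynamic contact laws and containers with edges are not treated here.

### 1.4. Method

Solutions are in general singular at the contact line [8, 9]. The nonlinear problem needs a Lipschitz interface, while for $m=0$ energy methods give only $u\in H^1$ and $h\in H^{3/2}$. We bridge this gap in three steps.

1. We prove a resolvent estimate without loss at the energy level. As in [11], the interface is controlled by testing the momentum equation with a field built from $h$.
2. Šneiberg's lemma [20] gains $\varepsilon$ derivatives, whatever the angle. Its combination with half-order time derivatives appears in [6] for linear parabolic systems.
3. Flows preserving the wall and the interface gain one tangential derivative, in the spirit of conormal estimates such as [16].

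Only two directions are transversal to the contact line. Hence $H^{1+\varepsilon}_*$ is an algebra, and the nonlinear estimates close.

## 2. Tools

### 2.1. Hilbert scales

Let $P$ be the Leray projection, $V^s=PH^s(\Omega)^3$ for $0\le s\le2$, and $V^{-s}=(V^s)'$. Let $\omega$ be the outer conormal of $\partial\Sigma$ in $\Sigma$. Let $A=1-\Delta_N$, where $\Delta_N$ is the Neumann Laplacian of $\Sigma$, and put $\mathcal H^s=D(A^{s/2})$. We use these standard facts [10, 15].

* The families $H^s(\Omega)$ and $V^s$ for $|s|\le2$, and the family $\mathcal H^s$, are Hilbert scales. That is, they have the form $D(M^s)$ with $M\ge1$ self-adjoint.
* $\mathcal H^s\subset H^s(\Sigma)$ for $s\ge0$. Moreover $\mathcal H^s=H^s(\Sigma)$ for $|s|<3/2$, and $\mathcal H^s=\{h\in H^s:\partial_\omega h=0\}$ for $3/2<s<7/2$.
* For $|s|<1/2$, multiplication by $\mathbf 1_{\Omega^\pm}$ is bounded on $H^s(\Omega)$, and $V^s$ is a closed subspace of $H^s(\Omega)^3$.
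* Smooth differential operators of order $j$ map $H^{s+j}$ to $H^s$ when $s>-1/2$.

Let $\rho_0,\mu_0,\beta_0$ be the coefficients in the reference configuration. Put $\gamma w=w\cdot\nu|_\Sigma$.

**Lemma 2.1 (Šneiberg).** *Let $\mathcal T:D(M^s)\to D(N^s)$ have norm at most $C$ for $|s|\le s_0$. If it has an inverse of norm at most $C$ for $s=0$, then it has an inverse of norm at most $2C$ for $|s|\le s_0/(4C^2)$.*

*Proof.* The function $\mathcal T(s)=N^s\mathcal TM^{-s}$ is holomorphic and bounded by $C$ in the complex disc $|s|<s_0$. The Schwarz lemma gives $\|\mathcal T(s)-\mathcal T(0)\|\le2C|s|/s_0$. Apply a Neumann series. ∎

### 2.2. Conormal regularity

Each $Z\in\mathcal Z$ generates a flow preserving $\Omega^\pm$, $\Sigma$ and $\partial\Omega$. The flow acts as a $C_0$-group $G_\tau$: on functions by composition, on divergence-free velocities by the Piola transform, and on functionals of velocities by duality. For any space $W$ carrying these actions, let $W_*$ be the intersection of the domains of their generators. This agrees with the earlier notation.

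Call a bounded operator $\mathcal T$ *regular* if $\|G_\tau\mathcal TG_{-\tau}-\mathcal T\|=O(|\tau|)$ for each $Z$. Sums, products and bounded inverses of regular operators are regular.

Smooth differential operators, traces, the inclusions $V^s\subset H^s$, and their transposes are regular, because conjugation changes their smooth coefficients by $O(|\tau|)$. Multiplication by $\rho_0$, $\mu_0$ or $\beta_0$ commutes with composition, so it is regular wherever it is bounded.

**Lemma 2.2.** *A regular operator $\mathcal T:W\to\widetilde W$ between reflexive spaces maps $W_*$ boundedly into $\widetilde W_*$.*

*Proof.* In a reflexive space, $f$ lies in the domain of the generator exactly when $\|G_\tau f-f\|=O(|\tau|)$. Write $\mathcal T^\tau=G_\tau\mathcal TG_{-\tau}$ and use
$$(G_\tau-1)\mathcal Tf=\mathcal T^\tau(G_\tau-1)f+(\mathcal T^\tau-\mathcal T)f.\qquad∎$$

Near each point there are coordinates $(y_1,y_2,z)$ in which the tangent fields are generated by $\partial_1$, by $\partial_2$ or $y_2\partial_2$, and by $\partial_z$ or $z\partial_z$. The second alternatives occur on $\partial\Omega=\{y_2=0\}$ and $\Sigma=\{z=0\}$, respectively. The field $\partial_1$ is always available.

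We extend across $y_2=0$ by a high-order reflection if $s>-1/2$, or by zero if $s\le0$. Both extensions commute with these fields. The commutators of these fields with a mollifier are uniformly bounded Fourier multipliers tending strongly to zero. Hence smooth functions are dense in $H^s_*$.

**Lemma 2.3 (products).** *Let $r'=r$ on $\Omega$ and $r'=r-\frac12$ on $\Sigma$. Then $H^{r'}_*$ embeds in the continuous functions, and*

$$\|fg\|_{H^s}\lesssim\|f\|_{H^s}\|g\|_{H^{r'}_*},\qquad\|fg\|_{H^s_*}\lesssim\|f\|_{H^s_*}\|g\|_{H^{r'}_*}\qquad(|s|\le r'),\tag{2.1}$$
$$\|fg\|_{H^s_*}\lesssim\|f\|_{H^s_*}\|g\|_{H^{r'}_*}+\|f\|_{H^{r'}_*}\|g\|_{H^s_*}\qquad(r'\le s\le3),\tag{2.2}$$
$$\|f\nabla g\|_{H^{\varepsilon-1}_*(\Omega)}\lesssim\|f\|_{H^\varepsilon_*(\Omega)}\|g\|_{H^r_*(\Omega)}.\tag{2.3}$$

*Proof.* Localise and extend to $\mathbb R^j$, where $j=3$ or $2$. Note that $r'>(j-1)/2$. Thus $\langle\xi\rangle^{-r'}\langle\xi_1\rangle^{-1}\in L^2(\mathbb R^j)$, which gives the embedding.

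If $\xi+\xi'+\xi''=0$, the two largest frequencies are comparable. For $|s|\le r'$ this gives
$$\langle\xi\rangle^{-s}\langle\xi'\rangle^{-r'}\langle\xi''\rangle^{s}\lesssim\min(\langle\xi\rangle,\langle\xi'\rangle,\langle\xi''\rangle)^{-r'}.$$
Write $\int fg\phi$ on the Fourier side. One of the three factors then carries an extra weight that is square integrable in the last $j-1$ variables. Apply Young's inequality $L^1*L^2\subset L^2$ in those variables. Then apply it in the first variable, using the weight $\langle\xi_1\rangle^{-1}$ for either $f$ or $g$. This yields
$$\|fg\|_{H^s}\lesssim\min\big\{\|f\|_{H^s}\|\langle\partial_1\rangle g\|_{H^{r'}},\ \|\langle\partial_1\rangle f\|_{H^s}\|g\|_{H^{r'}}\big\}.$$
Apply the two alternatives to the two terms of $Z(fg)=(Zf)g+fZg$ to obtain (2.1).

The case $s=0$, together with $\langle\xi''\rangle^s\lesssim\langle\xi\rangle^s+\langle\xi'\rangle^s$, gives
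$$\|fg\|_{H^s}\lesssim\|f\|_{H^s}\|g\|_{H^{r'}_*}+\|f\|_{H^{r'}}\|g\|_{H^s_*}\qquad(s\ge0).$$
The Leibniz rule now proves (2.2). Finally, (2.3) follows from (2.1), Lemma 2.2 and the identity $\langle f\partial_ig,\phi\rangle=\langle f,\partial_i(g\phi)\rangle-\langle fg,\partial_i\phi\rangle$. ∎

Fix $\chi\in C_c^\infty(-d/2,d/2)$ with $\chi(0)=1$.

**Lemma 2.4.** *There is a right inverse $\mathcal E$ of the trace on $\Sigma$, with values supported in $|z|\le d/2$, that maps $H^s_*(\Sigma)$ boundedly to $H^{s+1/2}_*(\Omega)$ for $-1/2<s\le3$.*

*Proof.* Localise $h$, reflect it, apply $\chi(z\langle D_y\rangle)$, and sum with cutoffs. By Plancherel's theorem this maps $H^s$ to $H^{s+1/2}$. The multiplier commutes with $\partial_1$ and $\partial_2$. Applying $z\partial_z$, or commuting with $y_2\partial_2$, replaces $\chi(t)$ by $t\chi'(t)$, up to a bounded multiplier in $y$. The same estimate applies to these terms. ∎

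### 2.3. Functions of time

Let $W_1=D(M)\subset W_0$ be Hilbert spaces. By Mikhlin's theorem for Hilbert-space-valued functions [7, Theorem 6.1.6], an operator symbol $\mathcal T(\tau)$ is an $L^p$ multiplier if $\mathcal T$ and $\tau\mathcal T'$ are bounded. It follows that $L^p(W_1)\cap H^{\kappa,p}(W_0)$ and $L^p(W_0)+H^{-\kappa,p}(W_1)$ have the respective equivalent norms

$$\|(M+\langle D_t\rangle^\kappa)f\|_{L^p(W_0)},\qquad\|M(M+\langle D_t\rangle^\kappa)^{-1}f\|_{L^p(W_0)}.\tag{2.4}$$

Define
$$\mathbb F=L^p(V^{\varepsilon-1})+H^{-1/2,p}(V^\varepsilon),\qquad\mathbb G=L^p(H^q(\partial\Sigma))\cap H^{q/k,p}(L^2(\partial\Sigma)),$$
where elements of $\mathbb F$ are regarded as functionals of velocities. For $0\le\tau\le1$, (2.4) gives

$$\mathbb U_*\subset H^{\tau/2,p}(H_*^{1+\varepsilon-\tau}),\qquad\mathbb H_*\subset H^{\tau,p}(H_*^{\ell-k\tau}),\qquad H^{-\tau/2,p}(V_*^{\varepsilon-1+\tau})\subset\mathbb F_*.\tag{2.5}$$

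Since $1/p<\varepsilon/6$, we have in particular

$$\mathbb U_*\subset C_b(H^r_*),\qquad\mathbb H_*\subset C_b(H^{\ell-\varepsilon/2}_*)\cap C^{1/2+\varepsilon/6}(H^1_*),\qquad\mathbb G_*\subset C_b(H^1(\partial\Sigma)).\tag{2.6}$$

For $0<\kappa<1$ and $2\le p<\infty$, Stein's characterisation [21] states that

$$\|f\|_{H^{\kappa,p}}\simeq\|f\|_{L^p}+\Big\|\Big(\int\|f(\cdot+\tau)-f\|^2\,|\tau|^{-1-2\kappa}d\tau\Big)^{1/2}\Big\|_{L^p}.\tag{2.7}$$

It extends to Hilbert-space-valued $f$ by Gaussian randomisation. Since $p>2$, multiplication by $\mathbf 1_{t>0}$ is bounded on $H^{-1/2,p}$ [17]. By differentiation, it is also bounded on the functions in $H^{1/2,p}$ that vanish at $t=0$.

For a space $\mathbb W$ of functions of time, let ${}_0\mathbb W(T)$ consist of the restrictions to $(-\infty,T)$ of elements supported in $[0,\infty)$. Denote the quotient norm by $\|\cdot\|_T$. If $f$ is supported in $[0,\infty)$, then $f-f(\cdot-T)$ has the same restriction as $f$. For the spaces above, it follows that

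$$\|f\|_T\to0\quad(T\to0),\qquad\|f\|_T\lesssim T^\kappa\|\langle D_t\rangle^\kappa f\|_{\mathbb W}\quad(0<\kappa<1).\tag{2.8}$$

## 3. The linear problem

### 3.1. Curvature, angle and chemical potential

Up to a constant, $E(\Gamma_h)=\int_\Sigma\Phi(y,h,\nabla h)+\int_{\partial\Sigma}\Phi^0(y,h)$. Here $\Phi^0$ is smooth, and
$$\Phi=\sigma\,|\nabla_x(z-h(y))|\,\Big|_{z=h}-[\rho]\int_0^h\Psi\,dz .$$
By (1.4) and the classical first variation formula,

$$DE(h)g=\int_\Sigma K(h)g+\sigma\int_{\partial\Sigma}C(h)g,\qquad K(h)=\Phi_h-\operatorname{div}\Phi_{\nabla h},\quad\sigma C(h)=\Phi_{\nabla h}\cdot\omega+\Phi^0_h.\tag{3.1}$$

Here $K(h)$ is the pullback of $K$ in (1.2), and $C(h)=0$ is exactly the contact angle condition.

At height zero, $\Phi=\sigma((1+e_z^{\tan}\cdot\nabla h)^2+|\nabla h|^2)^{1/2}$. Its Hessian in $\nabla h$ at $0$ is $\sigma I$. Therefore
$$L:=DK(0)=\sigma(1-\Delta_\Sigma)+(\text{order}\le1),\qquad C':=DC(0)=\partial_\omega+(\text{order }0).$$

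For a matrix field $\mathbf a$, consider the operator
$$\mathcal T_{\mathbf a}(\eta,g)=(\nabla^*(\mathbf a\nabla\eta)-\operatorname{tr}^*_\Sigma g,\ \operatorname{tr}_\Sigma\eta)$$
from $H^{1+s}(\Omega)\times H^{s-1/2}(\Sigma)$ to $H^{s-1}(\Omega)\times H^{s+1/2}(\Sigma)$.

**Lemma 3.1.** *There is $s_0\in(0,1/4]$ such that $\mathcal T_I$ is invertible for $|s|\le s_0$, with regular inverse. For $\mathbf a$ near $I$ in $H^r_*$, the operator $\mathcal T_{\mathbf a}$ is invertible between the corresponding conormal spaces, and its inverse is analytic in $\mathbf a$.*

*Proof.* For $s=0$, solve for $\eta$ with the prescribed trace by Lax–Milgram. The remaining functional vanishes on the kernel of the trace, so it equals $\operatorname{tr}_\Sigma^*g$ for a unique $g$. Now apply Lemmas 2.1 and 2.2, followed by (2.1) and a Neumann series. ∎

Put $F=\nabla\Theta$ and $\mathbf a=(\det F)F^{-1}F^{-\top}$. Define $(\mathcal S_hf,\Lambda_hf)=\mathcal T_{\mathbf a}^{-1}(0,f)$. Thus $\eta\circ\Theta=\mathcal S_hK(h)$. The operator $\Lambda=\Lambda_0$ is symmetric and annihilates constants. By Poincaré's inequality,

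$$\|f\|_{H^{1/2}}^2\lesssim\langle\Lambda f,f\rangle+\Big|\int_\Sigma f\Big|^2.\tag{3.2}$$

### 3.2. The resolvent estimate

Let $b=\bar u'|_{z=0}$. This is a smooth field on $\Sigma$, tangent to $\partial\Sigma$. Define
$$\langle Sw,\psi\rangle=\int_\Omega2\mu_0Dw:D\bar\psi+\int_{\partial\Omega}\beta_0w\cdot\bar\psi,$$
$$\mathcal L_\lambda(w,h)=\big(\lambda P\rho_0w+Sw+\gamma^*Lh,\ \ \lambda h+b\cdot\nabla h-\gamma w+m\Lambda Lh,\ \ C'h\big).$$
This operator maps $X=V^{1+\varepsilon}\times H^\ell(\Sigma)$ to $Y=V^{\varepsilon-1}\times H^{\ell-k}(\Sigma)\times H^q(\partial\Sigma)$. Writing $|\cdot|_s$ for the norm of order $s$, we use the parameter-dependent norms

$$\|(w,h)\|_{X_\lambda}=|w|_{1+\varepsilon}+\langle\lambda\rangle^{1/2}|w|_\varepsilon+|h|_\ell+\langle\lambda\rangle|h|_{\ell-k},$$
$$\|f\|_{Y_\lambda}=\inf_{f_1=f'+f''}\big(|f'|_{\varepsilon-1}+\langle\lambda\rangle^{-1/2}|f''|_\varepsilon\big)+|f_2|_{\ell-k}+|f_3|_q+\langle\lambda\rangle^{q/k}|f_3|_0 .$$

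**Proposition 3.2.** *There is $\varepsilon_0>0$ with the following property. For $0<\varepsilon\le\varepsilon_0$ and some $\lambda_0\geq1$, the operators $\mathcal L_\lambda:X_\lambda\to Y_\lambda$ are invertible for $\operatorname{Re}\lambda\ge\lambda_0$. They and their inverses are uniformly bounded there.*

*Proof.* We first study
$$\mathcal L^0_\lambda(w,h)=\big(\lambda P\rho_0w+Sw+\sigma\gamma^*Ah,\ \ \lambda h+b\cdot\nabla h-\gamma w+m\sigma\Lambda Ah\big)$$
from $V^{1+s}\times\mathcal H^{1+k/2+s}$ to $V^{s-1}\times\mathcal H^{1-k/2+s}$. Use the norms above with $\varepsilon$ replaced by $s$. Up to uniform equivalence of norms, both families are Hilbert scales in $s$. By Section 2.1 and Lemma 3.1, $\mathcal L^0_\lambda$ is bounded for $|s|\le s_0$, uniformly in $\lambda$.

*Step 1: the estimate at $s=0$.* Let $N$ and $D$ be the norms of $(w,h)$ and $\mathcal L^0_\lambda(w,h)$. Test the first equation with $w$ and the second with $\sigma Ah$, add, and take real parts. The coupling terms cancel. Since $b$ is tangent to $\partial\Sigma$, integration by parts gives $|\operatorname{Re}\langle b\cdot\nabla h,Ah\rangle|\lesssim|h|_1^2$. For large $\operatorname{Re}\lambda$, Korn's inequality therefore yields

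$$|w|_1^2+|h|_1^2+m\langle\Lambda Ah,Ah\rangle\lesssim DN.\tag{3.3}$$

We claim that

$$|h|_{1+k/2}^2\lesssim DN+|w|_1N.\tag{3.4}$$

For $m>0$ this follows from (3.2), (3.3) and $\int Ah=\int h$.

Let $m=0$. For $g$ with mean zero on each component of $\Sigma$, put
$$G(\cdot,z)=\chi(zA^{1/2})g,\qquad Rg=\big(\nabla(-\Delta_N)^{-1}\partial_zG,\ G\big).$$
The field $Rg$ is divergence free because $dx=dA\,dz$. It is tangent to $\partial\Omega$ by the Neumann condition, and $\gamma Rg=g$. The spectral theorem and $H^2$ regularity for $\Delta_N$ give
$$|Rg|_1\lesssim|g|_{1/2},\qquad|Rg|_0\lesssim|g|_{-1/2}.$$
Let $h^\circ$ be $h$ minus its mean on each component. Test the first equation with $\psi=RA^{1/2}h^\circ$. Then $\langle Ah,\gamma\psi\rangle=|h^\circ|^2_{3/2}$ and $|\psi|_1+|\lambda||\psi|_0\lesssim N$. Thus the inertial and viscous terms are both $O(|w|_1N)$, and the data term is $O(DN)$. Together with (3.3), this proves (3.4).

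The second equation, and the first tested with $w$, give
$$|\lambda||h|_{1-k/2}\lesssim D+|w|_1+|h|_{1+k/2},\qquad|\lambda||w|_0^2\lesssim DN+|w|_1N.$$
Altogether $N^2\lesssim D^2+DN+D^{1/2}N^{3/2}$. Hence $N\lesssim D$.

*Step 2: invertibility.* For $b=0$ and real $\lambda$, the form $\langle\mathcal L^0_\lambda(w,h),(\psi,-\sigma Ag)\rangle$ is Hermitian in $(w,h)$ and $(\psi,g)$. By Step 1 the operator is injective with closed range, so it is onto. Step 1 holds uniformly when $b$ is replaced by $\tau b$, $0\le\tau\le1$. The method of continuity gives invertibility for the given $b$ and all $\operatorname{Re}\lambda\ge\lambda_0$.

Lemma 2.1 now gives uniform invertibility at $s=\varepsilon$ for $0<\varepsilon\le\varepsilon_0$. Here $\varepsilon_0\le\min(s_0,1/8)$ does not depend on $\lambda$.

*Step 3: boundary data.* At $s=\varepsilon$ we have $\mathcal H^\ell=\{h\in H^\ell:\partial_\omega h=0\}$, and $A=1-\Delta_\Sigma$ on this space. The trace theorem gives $|\nabla h|_{H^q(\partial\Sigma)}\lesssim|h|_\ell$. Its endpoint version gives
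$$|\nabla h|_{L^2(\partial\Sigma)}\lesssim\|h\|_{B^{3/2}_{2,1}}\lesssim|h|_\ell^{1-q/k}|h|_{\ell-k}^{q/k}.$$
So every smooth first-order boundary operator is uniformly bounded into the third component of $Y_\lambda$.

Conversely, let $y_1$ be arclength on $\partial\Sigma$ and $y_2$ the distance to it. Put $M=(|\lambda|^{2/k}-\partial_1^2)^{1/2}$ and $h_f=-y_2\chi(y_2M)f$. For large $|\lambda|$ this is supported in a collar of $\partial\Sigma$, and $\partial_\omega h_f=f$. Plancherel's theorem gives $|h_f|_s\lesssim|M^{s-3/2}f|_0$ for $s>-1/2$. Hence
$$|h_f|_\ell+|\lambda||h_f|_{\ell-k}\lesssim|M^qf|_0 .$$
Subtracting $h_{f_3}$ proves the proposition with $\sigma(1-\Delta_\Sigma)$ and $\partial_\omega$ in place of $L$ and $C'$. By interpolation, the remaining terms have norm $O(|\lambda|^{-1/(2k)})$. They are absorbed by increasing $\lambda_0$. ∎

### 3.3. Maximal regularity

Let $\mathcal L$ be obtained from $\mathcal L_\lambda$ by replacing $\lambda$ with $\partial_t$. Put
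$$\mathbb X=P\mathbb U\times\mathbb H,\qquad\mathbb Y=\mathbb F\times L^p(H^{\ell-k}(\Sigma))\times\mathbb G.$$

**Proposition 3.3.** *(a) If $\mathcal L_\lambda^{-1}:Y_\lambda\to X_\lambda$ exists and is uniformly bounded on a line $\operatorname{Re}\lambda=\lambda_1$, then $\mathcal L:e^{\lambda_1t}\mathbb X_*\to e^{\lambda_1t}\mathbb Y_*$ is an isomorphism.*

*(b) For $0<T\le1$, the map $\mathcal L:{}_0\mathbb X_*(T)\to{}_0\mathbb Y_*(T)$ is an isomorphism. Its inverse is bounded by a constant $C_0$ independent of $T$.*

*Proof.* The operator $\partial_\lambda\mathcal L_\lambda:(w,h)\mapsto(P\rho_0w,h,0)$ has norm $O(\langle\lambda\rangle^{-1})$. Hence so does
$$\partial_\lambda\mathcal L_\lambda^{-1}=-\mathcal L_\lambda^{-1}(\partial_\lambda\mathcal L_\lambda)\mathcal L_\lambda^{-1}.$$
By (2.4) and Mikhlin's theorem, (a) holds without stars. The operator $\mathcal L$ is built from regular operators, so it and its inverse are regular. Lemma 2.2 gives (a).

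Take $\lambda_1=\lambda_0$. The inverse symbol is holomorphic and polynomially bounded to the right of this line. By the Paley–Wiener theorem and density, $\mathcal L^{-1}$ preserves support in every half-line $[t_0,\infty)$. Multiplication by a fixed cutoff in time now gives (b). ∎

## 4. The nonlinear operator

Put $B=F/\det F$. The Piola transform $\mathcal P_h\psi=(B\psi)\circ\Theta^{-1}$ preserves the divergence condition, tangency to $\partial\Omega$, and the flux through the interface. We write
$$u=\bar u+\mathcal P_hw,\qquad U=u\circ\Theta=\bar u\circ\Theta+Bw,\qquad v=(w,h).$$
Thus $v$ can be small even when $u$ is large. With $(\nabla U)_{ij}=\partial_jU_i$, put
$$\widetilde J=m[\rho]F^{-\top}\nabla\mathcal S_hK(h),\qquad\widetilde{\mathsf T}=2(\det F)\operatorname{sym}(\nabla UF^{-1})F^{-\top}.$$
Define $\mathcal N=(\mathcal N_1,\mathcal N_2,\mathcal N_3)$ by

$$\langle\mathcal I,\psi\rangle=\langle\partial_t(\rho_0F^\top U),\psi\rangle+\int_\Omega\rho_0\big((\nabla U)^\top-F^\top\nabla UF^{-1}\big)\Theta_t\cdot\psi+[\rho]\langle\Theta_t\cdot U,\gamma\psi\rangle,$$
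$$\begin{aligned}\langle\mathcal N_1(v),\psi\rangle={}&\langle\mathcal I,\psi\rangle+\int_\Omega F^\top\nabla UF^{-1}(\rho_0U+\widetilde J)\cdot\psi+\int_\Omega\mu_0\widetilde{\mathsf T}:\nabla(B\psi)\\&+\int_{\partial\Omega}\beta_0|(\operatorname{cof}F)n|\,U\cdot B\psi+\langle K(h),\gamma\psi\rangle,\end{aligned}$$
$$\mathcal N_2(v)=h_t-\gamma w-(\bar u^z-\bar u'\cdot\nabla h)|_{z=h}+m\Lambda_hK(h),\qquad\mathcal N_3(v)=C(h).$$

Here $\Theta_t=\theta_t\,e_z\circ\Theta$ in $\Omega$, and $\Theta_t=h_t\,e_z\circ\Theta$ on $\Sigma$.

For $c\ge0$ let $\mathbb W^c=\{f:\cosh(ct)f\in\mathbb W\}$. A direct sum $W\oplus\mathbb W^c$ consists of sums of a time-independent element of $W$ and an element of $\mathbb W^c$.

**Proposition 4.1.** *(a) $\mathcal N$ is a smooth map from a neighbourhood of $0$ in $X_*\oplus\mathbb X^c_*$ to $Y_*\oplus\mathbb Y^c_*$. It is local in time. The time-independent part of $\mathcal N(v^\circ+v)$ is $\mathcal N(v^\circ)$.*

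*(b) $D\mathcal N(0)=\mathcal L+\mathcal R$, where $\langle D_t\rangle^\kappa\mathcal R:\mathbb X_*\to\mathbb Y_*$ is bounded for some $\kappa>0$. If $\bar u=0$ and $\Sigma$ is an equilibrium, then $\mathcal R=0$.*

*Proof.* *Step 1: algebras.* For $s\in\{1+\varepsilon,\ell-\frac12\}$ put
$$\mathbb A^s=H^s_*(\Omega)\oplus\big(L^p(H^s_*)\cap H^{1/2,p}(H^\varepsilon_*)\big)^c .$$
This space embeds in $C_b(H^r_*)$, and it is a unital Banach algebra. Indeed, (2.2) controls the $L^p(H^s_*)$ norm of a product. For the other norm, use (2.7) and apply (2.1) with index $\varepsilon$ to time differences. The time weight can be placed on either time-dependent factor. By (2.5) and Lemma 2.4, both $\theta$ and $\nabla\theta$ lie in $\mathbb A^{\ell-1/2}$.

*Step 2: composition with smooth functions.* Let $j=(k+3)/2\in\{2,3\}$. By (2.6) and Lemma 2.4,
$$\theta\in\mathbb B:=H^j_*\oplus\big((L^p\cap L^\infty)(H^j_*)\cap H^{1,p}(H^\varepsilon_*)\big)^c\subset\mathbb A^{\ell-1/2}.$$
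By the trace bounds in Proposition 3.2 and by (2.4), the traces of $h$ and $\nabla h$ on $\partial\Sigma$ lie in $\mathbb B_\partial:=H^{q+1}(\partial\Sigma)\oplus\mathbb G_*^c$.

Let $f$ be a smooth function of $x$ and finitely many real variables. We claim that $g\mapsto f(\cdot,g)$ is bounded on bounded subsets of $\mathbb B$ and of $\mathbb B_\partial$.

* For $\mathbb B$, use that $H^j$ is an algebra stable under smooth functions, and apply the chain rule for $Z$ and $\partial_t$. The time derivative is estimated by (2.1).
* For $\mathbb B_\partial$, note that $\partial\Sigma$ is one-dimensional. Use Moser's inequality in $H^{q+1}$, the bound in $C_b(H^1)$, and (2.7) together with local Lipschitz continuity of composition on $H^1$.

In both cases, integrability and weighted decay follow by writing $f(g^\circ+g)-f(g^\circ)=g\tilde f(g^\circ,g)$ with $\tilde f$ smooth. In particular, both spaces are algebras. The Taylor remainder of $f$ is a quadratic expression in the increment times another smooth function. Hence these composition maps are differentiable and, by induction, smooth.

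The coefficients in $\mathcal N$ are built from $\nabla\theta$ and smooth functions of $(x,\theta)$. The operations used are sums, products, and reciprocals or square roots of quantities close to $1$. These operations are analytic in a Banach algebra. Consequently $F^{\pm1}$, $B^{\pm1}$, $\mathbf a$ and $U$ are smooth functions of $v$ with values in $\mathbb A^{1+\varepsilon}$. Likewise, $\Phi_h$ and $\Phi_{\nabla h}$ are traces of smooth $\mathbb A^{\ell-1/2}$-valued functions of $h$.

*Step 3: the terms of $\mathcal N$.* Write $W^\sharp=W\oplus L^p(W)^c$. Each of the following depends smoothly on $v$.

* $C(h)\in\mathbb B_\partial$, and $K(h)\in(H_*^{\ell-2})^\sharp$ by (3.1). Note that $\ell-2\ge\varepsilon-\frac12$.
* If $m>0$, Lemma 3.1 gives $\Lambda_hK(h)\in(H_*^{\varepsilon-1/2})^\sharp$ and $\widetilde J\in(H^\varepsilon_*)^\sharp$. The flux terms in $\mathcal N_2$ are traces of elements of $\mathbb A^{1+\varepsilon}$. This settles $\mathcal N_2$ and $\mathcal N_3$.
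* Since $F^\top U\in\mathbb A^{1+\varepsilon}$, we have $\partial_tP(\rho_0F^\top U)\in\mathbb F^c_*$.
* Up to factors in $\mathbb A^{1+\varepsilon}$, the two transport integrals involve $f\nabla U$ with $f\in\{\rho_0\Theta_t,\rho_0U,\widetilde J\}\subset(H^\varepsilon_*)^\sharp$. They lie in $(H^{\varepsilon-1}_*)^\sharp$ by (2.3).
* The viscous term is $B^\top\nabla^*(\mu_0\widetilde{\mathsf T})$ with $\widetilde{\mathsf T}\in(H^\varepsilon_*)^\sharp$. It lies in $(H^{\varepsilon-1}_*)^\sharp$ by (2.1).
* The wall term has a density in $(L^2_*(\partial\Omega))^\sharp$. The interface terms have densities in $(H^{\varepsilon-1/2}_*(\Sigma))^\sharp$, by (2.1) on $\Sigma$. The transposed traces map these spaces into $(V_*^{\varepsilon-1})^\sharp$.

This proves (a).

*Step 4: the remainder.* Differentiate at $0$ and subtract $\mathcal L$. Three kinds of terms remain.

The first kind contains no time derivative. These terms come from the convective integral, from varying $\bar u\circ\Theta$ or the flux of $\bar u$, and from varying $F$, $B$ or $\Lambda_h$. By (2.1), (2.3) and Lemma 3.1, their norms in $Y_*$ are bounded by a multiple of $\|w\|_{H^r_*}+\|h\|_{H_*^{\ell-\varepsilon/2}}$. For the variation of $\widetilde J$, which multiplies the smooth matrix $\nabla\bar u$, use Lemma 3.1 with $s=\varepsilon/2$. By (2.5), these terms gain $\varepsilon/6$ time derivatives.

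The second kind is $\partial_tP\rho_0(c_1\theta+c_2\nabla\theta)$ with smooth coefficients $c_i$. By (2.5), $\theta$ and $\nabla\theta$ lie in $H^{2/3,p}(H^\varepsilon_*)$. The gain is $1/6$.

The third kind is $\gamma^*(c_3h_t)$. By (2.5), $h_t\in H^{-1/12,p}(H_*^{\varepsilon-1/4})$ and $H^{-1/8,p}(V_*^{\varepsilon-3/4})\subset\mathbb F_*$. The gain is $1/24$.

If $\bar u=0$ and $K(0)$ is constant, then $\mathcal S_hK(0)$ is constant and $\Lambda_hK(0)=0$ for every $h$. All three kinds of terms then vanish. ∎

**Lemma 4.2.** *For $v$ near $0$ in $X_*\oplus\mathbb X_*$, the pair $(u,h)$ is a solution on $[0,T]$ if and only if $\mathcal N(v)=0$ on $(0,T)$.*

*Proof.* The angle condition is $\mathcal N_3=0$. For smooth time-independent $\zeta$ we have $\frac d{dt}\int_{\Omega^-(t)}\zeta=\langle h_t,\zeta\circ\Theta\rangle$. By (1.4) and the definition of $\Lambda_h$, (1.5) is therefore equivalent to $\mathcal N_2=0$. It implies, for almost every $t$,

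$$-[\rho]\langle h_t,\zeta\circ\Theta\rangle=\int_\Omega(\rho u+J)\cdot\nabla\zeta\qquad(\zeta\in H^1(\Omega)).\tag{4.1}$$

Assume now that $\mathcal N_2=\mathcal N_3=0$. For $\frac12<\kappa\le\frac12+\frac\varepsilon6$, let
$$\mathcal C^\kappa=C_c((0,T);V^1)\cap C^\kappa((0,T);L^2).$$
The functional $\mathcal N_1(v)$ is continuous on $\mathcal C^\kappa$, because $\mathcal C^\kappa\subset H^{1/2,p'}(L^2)$.

The maps $\mathcal P_h^{\pm1}$ are bounded on $\mathcal C^\kappa$. Indeed, (2.6) gives $\theta\in C^\kappa(L^\infty\cap W^{1,3})$. Thus $B^{\pm1}\in C^\kappa(L^3)$, and by (2.1) these matrices are continuous in time as multipliers of $H^1$. It remains to use $H^1\subset L^6$ and
$$\|g\circ\Theta(t)^{\pm1}-g\circ\Theta(t')^{\pm1}\|_{L^2}\lesssim\|\nabla g\|_{L^2}\|\theta(t)-\theta(t')\|_{L^\infty}.$$
This estimate follows by integrating along the $z$-lines.

Let $\varphi$ be a test field in (1.6), and put $\psi=\mathcal P_h^{-1}\varphi$. For smooth $h$ and $U$,
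$$(\partial_tu)\circ\Theta=\partial_tU-\nabla UF^{-1}\Theta_t,\qquad F^\top\partial_tU=\partial_t(F^\top U)+(\nabla U)^\top\Theta_t-\nabla(\Theta_t\cdot U).$$
Integrate the last gradient by parts in $\Omega^\pm$ and use the transport theorem. This gives

$$-\iint\rho u\cdot\partial_t\varphi=\int\langle\mathcal I,\psi\rangle\,dt-[\rho]\int\langle h_t,(u\cdot\varphi)\circ\Theta\rangle\,dt.\tag{4.2}$$

Also, by (3.1),
$$\delta E[\varphi]=\langle K(h),\gamma\psi\rangle+\sigma\int_{\partial\Sigma}C(h)\gamma\psi .$$
Neither identity uses an equation for $(U,h)$. Both therefore extend to our class by smooth approximation. Along the approximation, $\psi$ is bounded in $\mathcal C^\kappa$ and converges in $C(V^1)$, hence converges in $\mathcal C^{\kappa'}$ for $\kappa'<\kappa$.

Insert (4.1), with $\zeta=u\cdot\varphi$, into (4.2), and change variables in the remaining terms. The left side of (1.6) becomes $\int\langle\mathcal N_1(v),\psi\rangle\,dt$. Every element of $\mathcal C^\kappa$ is a limit of smooth test fields in $\mathcal C^{\kappa'}$, for $\frac12<\kappa'<\kappa$. Since $\mathcal P_h$ is an automorphism of both spaces, (1.6) is equivalent to $\mathcal N_1=0$. ∎

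## 5. Proof of Theorem 1

**Existence.** By Step 2 of Proposition 4.1, the change of variables $(U,h)\leftrightarrow(w,h)$ is smooth in both directions. So the datum defines $v_0\in X_*$ with $\|v_0\|\lesssim d_0$ and $\mathcal N_3(v_0)=0$. We look for $v\in{}_0\mathbb X_*(T)$ such that

$$\mathcal N(v_0+v)-\mathcal N(v_0)=-\mathbf 1_{(0,T)}\mathcal N(v_0)\quad\text{in }{}_0\mathbb Y_*(T).\tag{5.1}$$

The third component of the right side vanishes, so its norm is $O(T^{1/p})$.

By (2.8) and Proposition 4.1(b), $\mathcal R$ has norm $O(T^\kappa)$ on these spaces. Also, $D\mathcal N$ is continuous at $0$. Thus there is a radius $\delta_1>0$ such that, for small $T$ and $v_0$ and for $\|v\|_T,\|\tilde v\|_T\le\delta_1$,

$$\|\mathcal N(v_0+v)-\mathcal N(v_0+\tilde v)-\mathcal L(v-\tilde v)\|_T\le\frac1{2C_0}\|v-\tilde v\|_T.\tag{5.2}$$

To pass to the quotient norms here, choose almost optimal extensions of $\tilde v$ and $v-\tilde v$, and use locality in time.

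For small $T$, Proposition 3.3(b) and the contraction principle solve (5.1) with $\|v\|_T\le\delta_1/2$. The fixed point is Lipschitz in $v_0$. By (2.6), $v(0)=0$. By Lemma 4.2, $v_0+v$ gives a solution with the required initial value.

**Uniqueness.** Extend the constructed solution to a small element $v_1\in X_*\oplus\mathbb X_*$. Consider any other solution with the same datum, and let $t_0$ be the largest time up to which the two agree. Suppose $t_0<T$.

The differences of $U$ and of $h$ vanish at $t=0$. By Section 2.3, they extend by zero to negative times within their spaces. By (2.8), their restrictions to $(-\infty,t_0+\tau)$ have arbitrarily small norm when $\tau$ is small. Choose small extensions and pass to the variable $w$, applying $P$ to its extension. The second solution is then represented on $[0,t_0+\tau]$ by $v_1+v'$, where $v'\in\mathbb X_*$ is small and supported in $[t_0,\infty)$.

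Lemma 4.2 gives $\mathcal N(v_1+v')=\mathcal N(v_1)$ on $(-\infty,t_0+\tau)$. No term supported at $t=0$ occurs, since $\mathcal N_1$ is the sum of an $L^p_{\rm loc}$ function and the derivative of a continuous function. The argument for (5.2) applies at the base point $v_1$, with time translated by $t_0$. It gives $\|v'\|\le\frac12\|v'\|$ in the restricted norm. Hence $v'=0$ up to $t_0+\tau$, a contradiction.

**Smoothness in time.** We use Angenent's parameter trick [5]. Replace $\partial_t$ by $\tau^{-1}\partial_t$ in $\mathcal N$. The resulting operator is affine in $\tau^{-1}$. For $\tau$ near $1$, (5.1) is still solved by contraction, and the fixed point $v_\tau$ is smooth in $\tau$.

Fix $T'<T$. Uniqueness of the fixed point gives $v_\tau(t)=v(\tau t)$ for $t<T'$ and $\tau$ near $1$. Hence $(t\partial_t)^jv\in{}_0\mathbb X_*(T')$ for all $j$. Therefore $v\in C^\infty((0,T);X_*)$.

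**Energy law.** We now have $u\in C^1((0,T);L^2)\cap C((0,T);V^1)$. By approximation, we may test (1.6) with $u$ times a cutoff in time, reading $\delta E[\varphi]$ as $\langle K(h),\gamma\mathcal P_h^{-1}\varphi\rangle$. Use (4.1) with $\zeta=|u|^2/2$, together with
$$\frac d{dt}E(\Gamma_h)=\langle K(h),h_t\rangle=\delta E[u]-m\int_\Omega|\nabla\eta|^2 .$$
This gives (1.3). ∎

## 6. Proof of Theorem 2

The argument is a version of the principle of normal stability [18]. Here $b=0$ and $D\mathcal N(0)=\mathcal L$. Differentiating (3.1) gives
$$\langle Lh,g\rangle=Q(h,g)\qquad\text{whenever }C'h=0.$$
Since $Q\ge0$, the space $\mathcal K$ consists of the mean-zero functions $a$ with $La$ constant and $C'a=0$. By elliptic regularity, it is a finite-dimensional space of smooth functions.

The second component of $\mathcal L_\lambda(w,h)$ has integral $\lambda\int h$. Thus $\mathcal L_\lambda$ maps the subspace $X^\circ=\{\int h=0\}$ to the subspace $Y^\circ=\{\int f_2=0\}$. Likewise, $\int\mathcal N_2=\partial_t\int h$.

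**Step 1: the spectrum.** The differences $\mathcal L_\lambda-\mathcal L_{\lambda_0}$ are compact. So $\mathcal L_\lambda$ is Fredholm of index zero and $\mathcal L_\lambda^{-1}$ is meromorphic, both on the full spaces and on the mean-zero subspaces.

Let $\operatorname{Re}\lambda\ge0$ and $\mathcal L_\lambda(w,h)=0$ with $\int h=0$. The last condition is automatic if $\lambda\ne0$. Testing with $w$ gives
$$\lambda\int\rho_0|w|^2+\langle Sw,w\rangle+\bar\lambda Q(h,h)+m\langle\Lambda Lh,Lh\rangle=0.$$
Taking real parts gives $\langle Sw,w\rangle=0$. Since $\beta^\pm>0$, it follows that $w=0$. Then $\gamma^*Lh=0$, and testing with the fields $Rg$ shows that $Lh$ is constant. Hence $h\in\mathcal K$ and $\lambda h=0$.

So $0$ is the only possible pole in $\operatorname{Re}\lambda\ge0$, and the kernel of $\mathcal L_0$ in $X^\circ$ is $\{0\}\times\mathcal K$.

Next suppose that $\mathcal L_0(w,h)=(0,a,0)$ with $(w,h)\in X^\circ$ and $a\in\mathcal K$. Since $\langle Lh,a\rangle=Q(h,a)=0$, the same test shows that $w=0$ and that $Lh$ is constant. The second equation then gives $a=0$. Thus there are no Jordan chains, and on $Y^\circ$ the pole at $0$ is at most simple.

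Its residue $\Pi$ maps into $\{0\}\times\mathcal K$. Moreover $\Pi(0,a,0)=(0,a)$ for $a\in\mathcal K$, because $\mathcal L_\lambda(0,a)=\lambda(0,a,0)$.

Since $\partial_\lambda\mathcal L_\lambda=O(\langle\lambda\rangle^{-1})$, a Neumann series extends Proposition 3.2 to $\operatorname{Re}\lambda\ge-1$ with $|\lambda|$ large. We can therefore choose $c\in(0,1)$ such that there is no nonzero pole in $\operatorname{Re}\lambda\ge-c$. Proposition 3.3(a) then applies with $\lambda_1=-c$.

**Step 2: an isomorphism on the half-line.** Let $\mathbb X_+\subset\mathbb X_*^c$ and $\mathbb Y_+\subset\mathbb Y_*^c$ consist of the elements supported in $[0,\infty)$ whose second component has mean zero. Fix $\zeta\in C_c^\infty(\mathbb R)$ equal to $1$ on $[-1,1]$. Put $g=-\mathbf 1_{t>0}\zeta'$, so that $\int g=1$. We claim that

$$\mathbb X_+\times\mathcal K\to\mathbb Y_+,\qquad(v,a)\mapsto\mathcal Lv+g(t)(0,a,0)\tag{6.1}$$

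is an isomorphism.

Given $f\in\mathbb Y_+$, define $a$ by $(0,a)=\Pi\int f\,dt$. This is bounded in $f$ because of the exponential weight. Let $v\in e^{-ct}\mathbb X_*$ solve $\mathcal Lv=f-g\,(0,a,0)$. Its second component has mean zero.

Suppose first that $f$ is smooth in time and compactly supported in $(0,\infty)$. By the choice of $a$, the Laplace transform
$$\hat v(\lambda)=\mathcal L_\lambda^{-1}\big(\hat f(\lambda)-\hat g(\lambda)(0,a,0)\big)$$
has no pole at $0$. It is holomorphic and rapidly decreasing in $\operatorname{Re}\lambda\ge-c$, so $v$ vanishes for $t<0$. By density this holds for every $f\in\mathbb Y_+$. Thus (6.1) is onto.

If $(v,a)$ is in the kernel, integration in time gives $\mathcal L_0\int v\,dt=-(0,a,0)$. Step 1 gives $a=0$, and then $v=0$. This proves the claim.

**Step 3: the nonlinear problem.** Put $v^a=(0,h_a)$, so that $\mathcal N(v^a)=0$. For small $v_0\in X_*\cap X^\circ$, set
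$$v^\sharp=v^a+\zeta(t)(v_0-v^a).$$
By Proposition 4.1, $\mathcal N(v^\sharp)\in\mathbb Y^c_*$.

Let $\mathcal M$ multiply the first two components by $\mathbf 1_{t>0}$, and the third by a smooth function equal to $0$ for $t\le0$ and to $1$ for $t\ge1$. This operator is bounded on $\mathbb Y_*^c$ by Section 2.3. Hence
$$\Xi(v,a;v_0)=\mathcal N(v^\sharp+v)-\mathcal N(v^\sharp)+\mathcal M\mathcal N(v^\sharp)$$
is a smooth map into $\mathbb Y_+$, defined for small $(v,a)\in\mathbb X_+\times\mathcal K$ and small $v_0$. It vanishes at the origin, where its derivative in $(v,a)$ is (6.1). The implicit function theorem gives a zero with $\|v\|+|a|\lesssim\|v_0\|$.

If the datum is admissible, then $\mathcal N_3(v^\sharp)=C(h_0)=0$ on $[0,1]$. Hence $\Xi=0$ implies $\mathcal N(v^\sharp+v)=0$ for all $t>0$. By Lemma 4.2, $v^\sharp+v$ gives a global solution with datum $v_0$.

This solution is small in $X_*\oplus\mathbb X_*$, so the uniqueness argument of Section 5 applies at every time. Finally, $v^\sharp+v-v^a$ has norm $O(d_0)$ in $\mathbb X^c_*$. The embeddings (2.6) and Lemma 2.3 give the stated exponential convergence. ∎

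## References

1. H. Abels, H. Garcke, G. Grün, *Thermodynamically consistent, frame indifferent diffuse interface models for incompressible two-phase flows with different densities*, Math. Models Methods Appl. Sci. 22 (2012).
2. H. Abels, A. Poiatti, *Weak solutions to a sharp interface model for a two-phase flow of incompressible viscous fluids with different densities*, arXiv:2505.06423.
3. H. Abels, M. Rauchecker, M. Wilke, *Well-posedness and qualitative behaviour of the Mullins–Sekerka problem with ninety-degree angle boundary contact*, arXiv:1902.03611.
4. H. Abels, M. Wilke, *Well-posedness and qualitative behaviour of solutions for a two-phase Navier–Stokes–Mullins–Sekerka system*, Interfaces Free Bound. 15 (2013).
5. S. Angenent, *Nonlinear analytic semiflows*, Proc. Roy. Soc. Edinburgh Sect. A 115 (1990).
6. P. Auscher, S. Bortz, M. Egert, O. Saari, *On regularity of weak solutions to linear parabolic systems with measurable coefficients*, J. Math. Pures Appl. 121 (2019).
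7. J. Bergh, J. Löfström, *Interpolation Spaces*, Springer, 1976.
8. M. Fricke, M. Köhne, D. Bothe, *A kinematic evolution equation for the dynamic contact angle and some consequences*, arXiv:1810.00830.
9. M. V. Gnann, H. Knüpfer, K. M. Lam, N. Masmoudi, J. Sauer, *Stokes flow in a wedge with a moving contact point: well-posedness with a fixed contact angle and Navier slip*, arXiv:2611.22008.
10. P. Grisvard, *Caractérisation de quelques espaces d'interpolation*, Arch. Ration. Mech. Anal. 25 (1967).
11. Y. Guo, I. Tice, *Stability of contact lines in fluids: 2D Stokes flow*, arXiv:1603.03721; *2D Navier–Stokes flow*, arXiv:2010.15713.
12. Y. Guo, I. Tice, L. Wu, X. Yang, Y. Zheng, *Global well-posedness of contact lines: 2D Navier–Stokes flow*, arXiv:2407.17895.
13. Y. Guo, I. Tice, X. Yang, *Asymptotic stability of capillary surfaces in three dimensions*, arXiv:2611.40143.
14. S. Hensel, K. Stinson, *Weak solutions of Mullins–Sekerka flow as a Hilbert space gradient flow*, Arch. Ration. Mech. Anal. 248 (2024).
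15. J.-L. Lions, E. Magenes, *Non-Homogeneous Boundary Value Problems and Applications I*, Springer, 1972.
16. N. Masmoudi, F. Rousset, *Uniform regularity for the Navier–Stokes equation with Navier boundary condition*, Arch. Ration. Mech. Anal. 203 (2012).
17. M. Meyries, M. Veraar, *Pointwise multiplication on vector-valued function spaces with power weights*, J. Fourier Anal. Appl. 21 (2015).
18. J. Prüss, G. Simonett, *Moving Interfaces and Quasilinear Parabolic Evolution Equations*, Birkhäuser, 2016.
19. M. Rauchecker, M. Wilke, *Well-posedness and qualitative behaviour of a two-phase Navier–Stokes/Mullins–Sekerka system with boundary contact*, arXiv:2002.00668.
20. I. Ya. Šneiberg, *Spectral properties of linear operators in interpolation families of Banach spaces*, Mat. Issled. 9 (1974).
21. E. M. Stein, *The characterization of functions arising as potentials*, Bull. Amer. Math. Soc. 67 (1961).
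22. M. Wilke, *Rayleigh–Taylor instability for the two-phase Navier–Stokes equations with surface tension in cylindrical domains*, arXiv:1703.05214.
23. X. Yang, *Global well-posedness of sessile drop problem: 2D Navier–Stokes flow*, arXiv:2606.22384.
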